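\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\ori}{\operatorname{or}}
\newcommand{\mov}{\mathrm{mov}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\cpt}{\mathrm{cpt}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
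\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[A cohomological formula for the basic index]{A cohomological formula for the basic index\\ on an arbitrary Riemannian foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C12, 58J20, 58J22, 57R30}
\keywords{Riemannian foliation, basic index, Molino sheaf, transversally elliptic, Euler class}

\begin{abstract}
We express the index of every basic transversally elliptic differential operator on a Riemannian foliation of a closed manifold as an integral of characteristic classes. No condition is placed on the Molino sheaf, on the isotropy groups, or on the form of the operator near the singular strata, and no eta invariants occur. The integral is taken over an orbifold built from the Cartan subgroups of the isotropy groups, and it involves a compactly supported Euler class of the Molino sheaf. An example shows that this Euler class can carry the whole index. We also obtain a localized formula for all Killing foliations and a Gauss-Bonnet formula.
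\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,\cF)$ be a Riemannian foliation of a closed connected manifold, with normal bundle $Q$. Let $P:C_b^\infty(E^+)\to C_b^\infty(E^-)$ be a basic transversally elliptic differential operator with symbol $\sigma$, acting between foliated Hermitian bundles with basic connections. El Kacimi proved that $P$ has a finite index $\ind_b(P)$ and asked for a formula of Atiyah-Singer type \cite[Probl\`eme 2.8.9]{EK}. Our main theorem (Theorem \ref{main}) gives one with no further hypothesis:
\begin{equation}\label{intro}
\ind_b(P)=\sum_\alpha(-1)^{d_\alpha/2}\int_{I_\alpha}e_{\cpt}(\cR)\,\Td(TI)\,
\Av_c\!\left(\pi_!\ch_g(\sigma)\,\frac{\Lambda_g(\fk^{\mov})}{\Lambda_g(Q^{\mov})}\right).
\end{equation}
Precise definitions are given in Section \ref{inertia}. A point of the orbifold $I$ is a leaf closure together with a conjugacy class of cosets $c=hS$ in its isotropy group, where $S$ is a maximal torus in the centralizer of $h$. The sum is over the components $I_\alpha$ of even dimension $d_\alpha$. The bundle $\fk$ is Molino's commuting sheaf, and $\cR$ is the part of $\fk$ fixed by $c$, modulo the Lie algebra of $S$. The orbifold $I$ need not be compact, but $\cR$ has a natural Euler class $e_{\cpt}(\cR)$ with compact support. Apart from the factor $\Lambda_g(\fk^{\mov})$, which generalizes the density in the Weyl integration formula, the expression in parentheses is that of the Lefschetz formula. It has poles as a function of $g\in c$. The average $\Av_c$ takes the constant terms of its finitely many Laurent expansions and weights them by solid angles. When $\fk=0$, formula \eqref{intro} is Kawasaki's orbifold index theorem \cite{Kaw}.

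Two earlier formulas are closest to ours. Br\"uning, Kamber and Richardson \cite[Theorem 6.1]{BKR1}, using \cite{BKR2}, write the index of a basic Dirac operator as a sum of heat kernel integrals over blowups of the strata, with eta invariants of the normal spheres as coefficients. They assume that near each singular stratum the operator is homotopic to a product of a normal operator and an operator along the stratum. Gorokhovsky and Lott \cite[Theorem 1]{GL} obtain an integral of characteristic classes over the deepest stratum. They assume that the Molino sheaf is abelian, that its holonomy is trivial, and that all isotropy groups are connected, and they leave open whether these restrictions can be removed. Formula \eqref{intro} needs none of these four hypotheses, and it applies to operators of any order.

There are other approaches. The Berline-Vergne formula \cite{BV} computes the distributional index of the operator induced on the basic manifold, and \cite{V2} describes its multiplicities by splines. Liu \cite{Liu} relates the equivariant basic characteristic classes of a Killing foliation to classes on the basic manifold. Prokhorenkov and Richardson \cite{PR} localize the basic index when a suitable perturbation of the operator exists.

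To prove \eqref{intro}, we pass to a transversally elliptic symbol for a torus and shift the moment map of the cotangent bundle by a generic vector. This breaks the index into finitely many orbifold indices. That step is an adaptation of Atiyah's pushed symbols \cite{A} and of Paradan's localization \cite{P1}; see also \cite{DPV,P2}. We then average over the shift with respect to a Gaussian measure. The average turns the shifted level sets into an Euler class, and it allows the formula to descend from the torus to the foliation. Nicolaescu \cite{Nic} proved that the mean zero set of a Gaussian section is an Euler form, and we use a relative version of this principle. Cartan subgroups are due to Segal \cite{Seg}, and they were used to stratify inertia spaces in \cite{FPS}. A renormalized average of the Lefschetz integrand already appears in \cite{GL}.

Section \ref{prelim} recalls the reduction to a group action, and Section \ref{inertia} constructs the terms of the formula. The localization is carried out in Section \ref{torus} and the averaging in Section \ref{averaging}. The main theorem is proved in Section \ref{mainsec}.

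Three applications follow. Section \ref{killingsec} gives a formula on the deepest stratum for all Killing foliations, with no connectedness assumption on the isotropy groups. Section \ref{signature} shows that no such formula can hold for abelian Molino sheaves in general. Section \ref{euler} computes the basic Euler characteristic.

\section{Riemannian foliations and basic operators}\label{prelim}

\subsection{Basic definitions}

Let $q$ be the codimension of $\cF$. As in \cite{EK,BKR1}, the foliated Hermitian bundles $E^\pm$, of ranks $k^\pm$, carry basic metric connections. We put $E=E^+\oplus E^-$ and identify $Q$ with $Q^*$. A \textbf{basic differential operator} of order $l$ has the form $P=\sum_{i\le l}A_i\circ\nabla^i$, where $\nabla$ is the transverse covariant derivative and the $A_i$ are basic bundle maps. It is \textbf{transversally elliptic} if its principal symbol $\sigma(\eta):E^+\to E^-$ is invertible for $0\ne\eta\in Q$. Then $\ind_b(P)=\dim\ker P-\dim\operatorname{coker}P$, computed on smooth basic sections.

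For a compact Lie group $G$ acting isometrically on $Y$, let $X_Y$ be the vector field generated by $X\in\fg$. Let $T_GY$ be the set of vectors, identified with covectors, that are orthogonal to the orbits. For $u\in K_G(T_GY)$ we write $\ind^G(u)\in\mathbb Z$ for the multiplicity of the trivial representation in Atiyah's index of $u$. We use the standard properties of that index \cite{A}, \cite[Section 2]{P2}: it satisfies excision, it is multiplicative for products with an elliptic symbol, and $\ind^H$ on $Y$ agrees with $\ind^G$ on $G\times_HY$.

\subsection{Molino theory}

We recall the construction of \cite{EK} and \cite[Section 3.1]{BKR1}. Let $\widehat M\to M$ be the bundle of orthonormal frames of $Q$, $E^+$ and $E^-$, with group $G_0=O(q)\times U(k^+)\times U(k^-)$. The lifted foliation is transversally parallelized by the fundamental fields and the standard horizontal fields $V_1,\dots,V_q$. By \cite{Mo}, its leaf closures are the fibers of a map onto a closed $G_0$-manifold $\widehat W$, and the fields of the parallelism project to fields spanning $T\widehat W$. The bundles $Q$ and $E^\pm$ descend to $G_0$-bundles on $\widehat W$, whose invariant sections are the basic sections. The projected fields $V_i$ define an equivariant map $a:Q\to T\widehat W$. Replacing $\nabla$ by differentiation along these fields exhibits $P$ as the restriction to invariant sections of an equivariant operator with symbol $\sigma\circ a^*$.

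Embed $G_0$ in $G=U(m)$, where $m=q+k^++k^-$, and induce all these data up to $Y=G\times_{G_0}\widehat W$. We obtain an exact sequence of $G$-bundles on $Y$,
\begin{equation}\label{seq}
0\longrightarrow\fk\longrightarrow Q\oplus\fg\longrightarrow TY\longrightarrow0,
\qquad(\eta,X)\longmapsto a\eta+X_Y,
\end{equation}
and the equality
\begin{equation}\label{reduction}
\ind_b(P)=\ind^G(\sigma\circ a^*).
\end{equation}
Give $\fg$ the inner product $-\operatorname{tr}(XX')$ and $Y$ the quotient metric from \eqref{seq}. The adjoint of the surjection in \eqref{seq} then embeds $TY$ isometrically as $\fk^\perp$.

These objects have a direct meaning on $M$. The quotient $Y/G$ is the space of leaf closures. The isotropy group $G_y$ is the structure group of a leaf closure in $\widehat M$ over the corresponding leaf closure in $M$, and it acts faithfully on a fiber of $Q\oplus E$. A fiber of $\fk$ is the tangent space to a leaf closure in $\widehat M$ modulo the tangent space to the leaf. It is therefore a stalk of Molino's commuting sheaf, which consists of germs of transverse Killing fields lifted to $E$. If $E$ is associated to $Q$, this is the usual Molino sheaf of $\cF$. The germs that vanish at the given point form the isotropy algebra $\fg_y=\fk_y\cap\fg$.

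\section{The inertia orbifold and its characteristic classes}\label{inertia}

\subsection{Cartan cosets}

A \textbf{Cartan coset} of a compact Lie group $H$ is a subset $c=hS$, where $h\in H$ and $S$ is a maximal torus of the centralizer of $h$. Equivalently, $h$ commutes with the torus $S$, and the part $\fh^c$ of $\fh$ fixed by $c$ equals $\fs$.

Let $T\subset G$ be the diagonal torus and $\sW$ its Weyl group. Let $\cC$ be the finite, $\sW$-invariant set of all connected components of the isotropy groups $T_y$, $y\in Y$. A Cartan coset $c$ of $G_y$ consists of commuting unitary matrices, so after moving $y$ in its orbit we have $c\subset T$. Then $\fs\subset\ft_y\subset\fg_y^c=\fs$, and so $c\in\cC$.

Fix $c=hS\in\cC$. Its centralizer $Z(c)$ in $G$ is a product of unitary groups with maximal torus $T$. Put $N(c)=\{g\in G:gcg^{-1}=c\}$. The conjugacy of maximal tori in $Z(c)$ shows that two members of $\cC$ are $G$-conjugate exactly when they are $\sW$-conjugate. It also shows that
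\begin{equation}\label{weyl}
N(c)/Z(c)\cong\sW_c/\sW_{Z(c)},
\end{equation}
where $\sW_c$ is the stabilizer of $c$ and $\sW_{Z(c)}$ is the Weyl group of $Z(c)$.

The group $K(c)=N(c)/S$ has Lie algebra $\fa=\fg^c\ominus\fs$, where $\ominus$ denotes the orthogonal complement. It acts on the closed manifold $Y^c$ of points fixed by $c$, with isotropy algebras $\fa_y=\fg_y^c\ominus\fs$. The open set $Y^c_{\reg}$ where this action is locally free thus consists of the points $y$ such that $c$ is a Cartan coset of $G_y$. We call the other points of $Y^c$ \textbf{singular}.

\begin{definition}
The \textbf{inertia orbifold} is $I=\coprod I_c$, where $I_c=Y^c_{\reg}/K(c)$ and $c$ runs over representatives of $\cC/\sW$.
\end{definition}

The local group of $I$ at $(y,c)$ is $(N(c)\cap G_y)/S$, and it need not act effectively. As usual, an integral over a connected orbifold is divided by the order of its generic local group.

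Over $Y^c$, a $G$-bundle splits as $V=V^c\oplus V^{\mov}$, where $V^c$ is the part fixed by $c$. The \textbf{residual Molino bundle} is the $K(c)$-bundle $\cR=\fk^c\ominus\fs$, and we denote its rank by $r$. From \eqref{seq} we get
\begin{equation}\label{seqc}
0\longrightarrow\cR\longrightarrow Q^c\oplus\fa\longrightarrow TY^c\longrightarrow0 .
\end{equation}
On the regular part this gives $TI\cong Q^c/\cR$. We put $d=\rk Q^c-r$, which is the dimension of $I$ there. The numbers $d$ and $r$ depend on the component.

We use the Cartan model of equivariant cohomology \cite[Chapter 7]{BGV}, with coefficients twisted by orientation bundles when necessary. Where an action is locally free, the Chern-Weil map turns equivariant forms into forms on the quotient without enlarging supports. We omit this map from the notation.

\subsection{The compactly supported Euler class}

In this subsection $K=K(c)$ and $B=Y^c$, and all connections on $\cR$ are metric and $K$-invariant. The moment of a connection is $\mathfrak m(X)=\mathcal L_X-\nabla_{X_B}$. Its equivariant Euler form $e(\cR,\nabla)$ is the normalized Pfaffian of $\nabla^2+\mathfrak m$, and it is zero when $r$ is odd.

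By \eqref{seqc} we have $\cR_y\cap\fa=\fa_y$. Each $X\in\fa$ therefore defines a section of $\cR$ over the zero set $B^X$ of $X_B$.

\begin{definition}
A connection on $\cR$ is \textbf{tame} if for every $X\in\fa$ the section $X$ is parallel along $B^X$. A \textbf{null structure} over an invariant submanifold is an invariant reduction of $\cR$ to a closed subgroup of $O(r)$ whose Lie algebra consists of singular matrices. A tame connection is \textbf{admissible} if every singular point has an invariant neighborhood carrying a parallel null structure.
\end{definition}

\begin{proposition}\label{admissible}
Admissible connections exist, and their Euler forms vanish near the singular set. The resulting compactly supported class
\[
e_{\cpt}(\cR)\in H^r_{\cpt}(I_c;\ori\cR)
\]
does not depend on the admissible connection.
\end{proposition}

\begin{proof}
Where a null structure is parallel, $\nabla^2$ and $\mathfrak m$ take values in its adjoint bundle, on which the Pfaffian is zero. This proves the vanishing.

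The orthogonal projection to $\cR$ of $\nabla^{Q^c}\oplus d$ is tame, for any invariant metric connection $\nabla^{Q^c}$. We modify it one stratum at a time. Order the singular orbit type strata $B_1,B_2,\dots$ so that each union $B_1\cup\dots\cup B_k$ is closed. Suppose that $\nabla$ is tame. Let $\cU$ be the open set of points near which some null structure is parallel, and suppose that $\cU\supset B_1\cup\dots\cup B_{k-1}$. Then $C=B_k\setminus\cU$ is compact.

For $v\in T_yB_k$, let $\theta(v)\in\fa_y^\perp$ be the element that generates the orthogonal projection of $v$ to the orbit. On $B_k$ put $\nabla'=\nabla+\mathfrak m(\theta)$. This connection has three properties.

(i) It preserves every null structure that $\nabla$ preserves, because $\mathfrak m$ takes values in the adjoint bundle of such a structure.

(ii) It is tame along $B_k$. Indeed, let $v$ be tangent to $B_k\cap B^X$, and put $X'=\theta(v)$. By equivariance $[X,X']=0$. Hence $X'_B$ is tangent to $B^X$, and both $\mathcal L_{X'}$ and $\nabla_{X'_B}$ annihilate the section $X$.

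(iii) It preserves a null structure over all of $B_k$. Let $H$ be an isotropy group occurring in $B_k$, and fix an orthonormal basis of $\fh\neq0$. At the points with isotropy group $H$, take the frames of $\cR$ that begin with this basis, and translate them by $K$. This reduces $\cR|_{B_k}$ to the group $\operatorname{Ad}(N_K(H))|_\fh\times O(r-\dim\fh)$. The first factor has Lie algebra $\operatorname{ad}\fh$, so the reduction is a null structure. Along the orbits, $\nabla'$ is a Lie derivative and preserves the reduction. At a point with isotropy group $H$, a vector of $TB_k$ orthogonal to the orbit is tangent to $B^H$. In such a direction $\nabla'=\nabla$, and the chosen basis is parallel by tameness.

Now take a thin invariant tube, with projection $p$, over a relatively compact neighborhood of $C$ in $B_k$. Choose an invariant cutoff function $\chi$ that has compact support in the tube, equals $1$ near $C$, and vanishes near the earlier strata. On the tube, identify $\cR$ with $p^*\cR$ by radial $\nabla$-parallel transport, and put
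\[
\widetilde\nabla=(1-\chi)\nabla+\chi\,p^*\nabla'.
\]
The radial segment through a point of $B^X$ lies in $B^X$. So the section $X$ is a pullback under $p$, and $\widetilde\nabla$ is tame by (ii). A $\nabla$-parallel null structure near a point of $B_k\cap\cU$ is also a pullback, so it is $\widetilde\nabla$-parallel by (i). Near $C$, the pullback of the structure in (iii) is parallel. Nothing has changed near the earlier strata. This completes the induction.

Given two admissible connections, join them by a linear path that is constant near its ends. This is a tame connection on $B\times[0,1]$, admissible near the ends. The construction above makes it admissible without changing it near the ends. The two Euler forms then differ by the differential of a form vanishing near the singular set.
\end{proof}

\subsection{The renormalized integrand}

Let $V$ be a complex $Z(c)$-bundle on $Y^c$. Decompose it as $\bigoplus V_\chi$ according to the characters of the group generated by $c$. For $g$ in the complexified coset $c\exp(i\fs)$, put
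\[
\ch_g(V)=\sum_\chi\chi(g)\ch(V_\chi),
\]
where $\ch$ is the $\fa$-equivariant Chern character. For a real bundle $V$, let $\Td(V)$ be the Todd class of $V\otimes\C$, and put
\[
\Lambda_g(V)=\sum_k(-1)^k\ch_g(\Lambda^kV\otimes\C).
\]
The restriction of $\sigma$ to $Q^c$ has a Chern character $\ch_g(\sigma)$ with compact support in the fibers. Let $\pi_!\ch_g(\sigma)$ be its integral over the fibers of $Q^c$. Define
\begin{equation}\label{Phi}
\Phi_c(g)=\frac{\Td(Q^c)}{\Td(\cR)}\;\pi_!\ch_g(\sigma)\;\frac{\Lambda_g(\fk^{\mov})}{\Lambda_g(Q^{\mov})}.
\end{equation}
The first factor represents $\Td(TI)$ on $I$. In each degree, $\Phi_c$ is a rational function of $g$.

Let $dg$ be the invariant probability measure on $c$, and let $\gamma_\fs$ be the probability measure on $\fs$ proportional to $e^{-|\beta|^2}d\beta$. If no nonzero weight of $S$ on $Q^{\mov}$ vanishes at $\beta\in\fs$, then $\Phi_c$ has no pole on $c\exp(i\beta)$.

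\begin{definition}
The \textbf{renormalized average} of $\Phi_c$ is
\[
\Av_c(\Phi_c)=\int_\fs\left(\int_c\Phi_c(g\exp i\beta)\,dg\right)d\gamma_\fs(\beta).
\]
\end{definition}

The inner integral is the constant term of a Laurent expansion, and it depends only on the chamber of $\beta$ in the complement of the weight hyperplanes. So $\Av_c$ is a finite sum of constant terms, weighted by the solid angles of the chambers. For example, if $c$ is the unit circle, the average of $z^k/(1-z)$ is $\frac12$ for $k\le0$ and $-\frac12$ for $k>0$.

If the connections are chosen $N(c)$-invariant, then $\Av_c(\Phi_c)$ is a closed $K(c)$-equivariant form on $Y^c$. It defines a class on $I_c$ with coefficients in $\ori Q^c$. Its product with $e_{\cpt}(\cR)$ has coefficients in $\ori TI$ and can be integrated.

\section{The equivariant index for the maximal torus}\label{torus}

\subsection{Reduction to the torus}

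Put $Q'=Q\oplus(\fg\ominus\ft)$, so that $Q\oplus\fg=Q'\oplus\ft$. Write the isometric embedding of $TY$ as
\[
(j,\mu):TY\longrightarrow Q'\oplus\ft .
\]
Here $\mu$ is the adjoint of $X\mapsto X_Y$, and $T_TY=\mu^{-1}(0)$. Let $\tau$ be the de Rham symbol, from even to odd forms, on $\fg\ominus\ft$. The product $\sigma'=\sigma\boxtimes\tau$ is invertible off the zero section of $Q'$.

\begin{lemma}\label{abelian}
We have $|\sW|\ind_b(P)=\ind^T(\sigma'\circ j)$.
\end{lemma}

\begin{proof}
The equivariant index of the de Rham operator of $G/T$ is $|\sW|$ times the trivial representation. By \eqref{reduction}, the product of its symbol with $\sigma\circ a^*$ has invariant index $|\sW|\ind_b(P)$ on $Y\times G/T\cong G\times_TY$. A covector $(\zeta,\xi)$ at $(y,T)$ is orthogonal to the $G$-orbit exactly when $\mu(\zeta)=0$ and $-\xi$ is the $(\fg\ominus\ft)$-component of $j\zeta$. Since $\tau(-\xi)=-\tau(\xi)$, the product is induced from the class of $\sigma'\circ j$.
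\end{proof}

\subsection{Localization on the strata}

A \textbf{stratum} $\Sigma$ is a connected component of a set $\{y:\ft_y=\fs\}$. There are finitely many strata. For a given one, put $S=\exp\fs$, $T'=T/S$ and $\ft'=\ft\ominus\fs$. The torus $T'$ acts locally freely on $\Sigma$, and $S$ fixes no nonzero vector of the normal bundle $\cN$. Choose an invariant connection on $\cN$ for which the $\ft'$-orbits are horizontal. In the resulting splitting of the cotangent bundle,
\begin{equation}\label{TN}
T_T\cN=\{(x,w;\zeta,\nu):\ \zeta\in(T_T\Sigma)_x,\ \ w,\nu\in\cN_x,\ \ \nu\perp\fs w\}.
\end{equation}
Suppose that $\beta\in\fs$ acts invertibly on $\cN$. Let $\cN_+\subset\cN\otimes\C$ be the subbundle contracted by $\exp(i\beta)$, and put
\[
\mathcal S_\beta=(-1)^{\rk\cN_+}\det\cN_+\otimes\operatorname{Sym}(\cN_+\oplus\cN_+).
\]
Every weight of $S$ occurs in this series with finite multiplicity. Its Chern character at $g\exp(i\beta)$, for $g\in T$ fixing the base point, converges to $\Lambda_{g\exp i\beta}(\cN)^{-1}$.

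We need the following form of Atiyah's calculation.

\begin{lemma}\label{push}
Let $u\in K_T(T_T\Sigma\times_\Sigma\cN)$, and define $u^\beta\in K_T(T_T\cN)$ by
\[
u^\beta(x,w;\zeta,\nu)=u(x;\zeta,\nu+\beta w).
\]
Then $\ind^T(u^\beta)=\ind^T(u|_{\nu=0}\otimes\mathcal S_{\kappa\beta})$, where $\kappa=\pm1$ is a universal sign fixed by conventions.
\end{lemma}

\begin{proof}
The element $\beta$ gives $\cN$ a complex structure. By the Thom isomorphism, $u$ is the product of a class $u_0\in K_T(T_T\Sigma)$ with the Bott symbol of $\cN$, and $u|_{\nu=0}=u_0\otimes\Lambda_{-1}\cN$. So $u^\beta$ is the product of $u_0$ with the Bott symbol pushed by $\beta$. The index of this product is the index of $u_0$ twisted by the inverse of $\Lambda_{-1}\overline{\cN}$, expanded in the direction determined by $\beta$; see \cite[Theorems 3.5 and 8.1]{A} and \cite[Section 5]{P1}. Finally, $\mathcal S_{\kappa\beta}$ is the inverse of $\Lambda_{-1}\cN\otimes\Lambda_{-1}\overline{\cN}$ expanded in the same direction.
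\end{proof}

The value of $\kappa$ will play no role. For $\eps\in\ft$, write $\eps=\eps_\fs+\eps'$ with $\eps_\fs\in\fs$ and $\eps'\in\ft'$. Call $\eps$ \textbf{generic} if the following two conditions hold for every isotropy algebra $\fs$ of $T$:
\begin{enumerate}
\item $\eps'$ is not orthogonal to any isotropy algebra that properly contains $\fs$;
\item no nonzero weight of $\fs$ on $(Q\oplus\fg)|_{Y^S}$ vanishes at $\eps_\fs$.
\end{enumerate}
These conditions exclude finitely many proper subspaces of $\ft$. Let $\lambda_\Sigma$ be the unique vector field on $\Sigma$ that is tangent to the orbits and satisfies $\mu(\lambda_\Sigma)=\eps'$.

\begin{proposition}\label{localization}
Let $\eps$ be generic. The symbol $\sigma_\Sigma(\zeta)=\sigma'(j(\zeta+\lambda_\Sigma))$ has compact support in $T_T\Sigma$, and
\[
\ind^T(\sigma'\circ j)=\sum_\Sigma\ind^T(\sigma_\Sigma\otimes\mathcal S_{\kappa\eps_\fs}).
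\]
\end{proposition}

\begin{proof}
Let $C_\Sigma$ be the set of $x$ in the closure of $\Sigma$ for which some $v\in T_xY$ satisfies $jv=0$ and $\mu v=\eps'$. Such a vector has length $|\eps'|$, so $C_\Sigma$ is compact. Since $\mu(T_xY)\perp\ft_x$, condition (1) gives $C_\Sigma\subset\Sigma$. This proves the first assertion, and it shows that the sets $C_\Sigma$ are disjoint.

Define nonnegative operators $A_y$ on $\ft$ by $A_yX=\mu(X_Y(y))$. For $\delta>0$ put
\[
X_\delta(y)=(A_y+\delta)^{-1}\eps,\qquad\lambda_\delta(y)=(X_\delta(y))_Y(y),\qquad b_\delta=\delta X_\delta .
\]
Then $\mu(\lambda_\delta)=\eps-b_\delta$, and both $|\mu(\lambda_\delta)|$ and $|b_\delta|$ are at most $|\eps|$. Consider the symbols $\sigma'(j(\zeta+t\lambda_\delta))$ on $T_TY$, for $0\le t\le1$. At a point of their support,
\begin{equation}\label{bound}
|\zeta|^2+t^2|\lambda_\delta|^2=|\mu(t\lambda_\delta)|^2\le|\eps|^2 .
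\end{equation}
They therefore form a homotopy from $\sigma'\circ j$ to the symbol at $t=1$, which we call $\sigma_\delta$.

\emph{The support of $\sigma_\delta$.} Take points $(y_k,\zeta_k)$ in the support of $\sigma_{\delta_k}$, with $\delta_k\to0$. Passing to a subsequence, we may assume that $y_k\to y$, that $\zeta_k+\lambda_{\delta_k}(y_k)\to v$, and that $b_{\delta_k}(y_k)\to b$. By \eqref{bound},
\begin{equation}\label{small}
|(b_\delta)_Y|=\delta|\lambda_\delta|\le\delta|\eps|\quad\text{on the support of }\sigma_\delta .
\end{equation}
Hence $b\in\fs:=\ft_y$, while $\eps-b=\mu v$ is orthogonal to $\fs$. So $b=\eps_\fs$, and $y\in C_\Sigma$ for the stratum $\Sigma$ through $y$. It follows that for small $\delta$ each point of the support lies close to some $C_\Sigma$, with $b_\delta$ close to $\eps_\fs$ there.

Choose a relatively compact invariant neighborhood $\Sigma_0$ of $C_\Sigma$ in $\Sigma$, and use normal exponential coordinates $(x,w)$ over it. The vertical component of $(b_\delta)_Y$ is $(b_\delta)_\fs w$. By condition (2), its length on the support is at least a fixed multiple of $|w|$. Thus \eqref{small} gives $|w|\le L\delta$, with $L$ independent of $\delta$. By excision, $\ind^T(\sigma_\delta)$ is the sum of the contributions of the disjoint tubes $\{x\in\Sigma_0,\ |w|<2L\delta\}$.

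\emph{Rescaling.} By \eqref{TN}, the map $(x,w;\zeta,\nu)\mapsto(x,\delta w;\zeta,\nu)$ preserves $T_T\cN$. It is equivariantly isotopic to the identity, so we may pull the symbol back by it to the fixed tube $|w|<2L$.

At the point $(x,\delta w)$, the fields generated by $\fs$ are vertical and of size $O(\delta)$. Vertical and horizontal vectors are orthogonal up to $O(\delta)$. So the $\fs$-rows and $\fs$-columns of $A$ are $O(\delta^2)$. Its $\ft'$-block is $A'_x+O(\delta)$, where $A'_x=A_x|_{\ft'}$ is invertible. Since $|X_\delta|\le|\eps|/\delta$, the equation $(A+\delta)X_\delta=\eps$ yields
\[
\delta\,(X_\delta)_\fs=\eps_\fs+O(\delta),\qquad(X_\delta)'=(A'_x)^{-1}\eps'+O(\delta).
\]
Therefore $\lambda_\delta(x,\delta w)$ converges uniformly to $(\lambda_\Sigma(x),\eps_\fs w)$. The rescaled symbols extend continuously to $\delta=0$, with limit $u^{\eps_\fs}$, where
\[
u(x;\zeta,\nu)=\sigma'(j(\zeta+\lambda_\Sigma+\nu)).
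\]
The support of the limit lies over $C_\Sigma$. On it we have $|\eps_\fs w|\le|\eps|$, because $\nu\perp\eps_\fs w$. After enlarging $L$, all these symbols are supported in one compact set, and so they define the same class. Lemma \ref{push} completes the proof.
\end{proof}

\subsection{The cohomological form}

We recall the orbifold index theorem \cite{Kaw}, in the form given in \cite{V1}, which allows ineffective orbifolds. If a torus $T'$ acts locally freely on $\Sigma$ and $u\in K_{T'}(T_{T'}\Sigma)$, then
\begin{equation}\label{kawasaki}
\ind^{T'}(u)=\sum_{c\in T'}\pm\int_{T(\Sigma^c/T')}\frac{\ch_c(u)\,\Td(T(\Sigma^c/T'))}{\Lambda_c(T\Sigma^{\mov})}.
\end{equation}
The fibers of the tangent bundle are oriented like the base. The sign depends only on the dimension $n$ of the component of $\Sigma^c/T'$, and it is $(-1)^{n/2}$ for even $n$. The case of noncompact $\Sigma$ follows from the compact case by doubling and excision.

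For $c=hS\in\cC$, let $\Theta$ be a $T'$-equivariant Thom form of $Q'^c\to Y^c$ with compact support in the fibers. Put
\[
\mathcal M_c(\eps')=\{v\in TY^c:\mu v=\eps'\}/T'.
\]
For generic $\eps$, this is an affine bundle over the quotient of the set where $T'$ acts locally freely, modeled on the tangent bundle of that quotient. With the sign from \eqref{kawasaki}, define a closed $T'$-equivariant form on $Y^c$ by
\[
\Omega_c(\beta)=\pm\Td(TY^c)\int_c\frac{\pi_!\ch_{g\exp i\beta}(\sigma')}{\Lambda_{g\exp i\beta}(TY^{\mov})}\,dg .
\]
Here $\pi_!$ is integration over the fibers of $Q'^c$.

\begin{corollary}\label{shifted}
For generic $\eps$,
\[
|\sW|\ind_b(P)=\sum_{c\in\cC}\int_{\mathcal M_c(\eps')}j^*\Theta\wedge\Omega_c(\kappa\eps_\fs).
\]
\end{corollary}

\begin{proof}
Combine Lemma \ref{abelian} with Proposition \ref{localization}. In the term of a stratum $\Sigma$, only the $S$-invariant part of $\sigma_\Sigma\otimes\mathcal S_{\kappa\eps_\fs}$ contributes. This part is a finite sum, and we apply \eqref{kawasaki} to it. The elements of $T'$ with fixed points in $\Sigma$ are members of $\cC$.

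For any $T$-equivariant class $u$ and any $\beta\in\fs$, we have $\ch_c(u^S)=\int_c\ch_{g\exp i\beta}(u)\,dg$. With $\beta=\kappa\eps_\fs$, the series $\mathcal S_\beta$ sums to $\Lambda_{g\exp i\beta}(\cN)^{-1}$. Together with the denominator in \eqref{kawasaki}, this gives the denominator of $\Omega_c$. Translation by $\lambda_\Sigma$ identifies the union of the orbifolds $T(\Sigma^c/T')$ with $\mathcal M_c(\eps')$. Finally, by the Thom isomorphism, $\ch_g(\sigma')$ is cohomologous on $Q'^c$ to $\Theta\wedge\pi_!\ch_g(\sigma')$.
\end{proof}

\begin{lemma}\label{Omega}
On a component of $Y^c$ where $\rk Q^c$ is odd, $\Omega_c(\beta)$ is exact. On a component where $d$ and $r$ are even, it is cohomologous to
\[
(-1)^{d/2}\,e(\fg^c\ominus\ft)\int_c\Phi_c(g\exp i\beta)\,dg .
\]
\end{lemma}

\begin{proof}
Since $\sigma(-\eta)=\pm\sigma(\eta)$, the antipodal map of $Q^c$ preserves the class of $\sigma$. In odd rank it reverses the orientation of the fibers, so the class $\pi_!\ch_g(\sigma')$ is zero.

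For the second assertion, put $F=\fg^c\ominus\ft$ and $\dim F=2f$. Then $\dim Y^c-\dim T'=d+2f$. The restriction of $\tau$ to $F$ is the de Rham symbol of $F$ tensored with $\Lambda_{-1}(\fg^{\mov}\otimes\C)$. Hence
\[
\pi_!\ch_g(\sigma')=\pi_!\ch_g(\sigma)\cdot(-1)^f\,e(F)\Td(F)^{-1}\Lambda_g(\fg^{\mov}).
\]
The sequences \eqref{seqc} and \eqref{seq} give
\[
\Td(TY^c)=\frac{\Td(Q^c)\Td(F)}{\Td(\cR)},\qquad
\Lambda_g(TY^{\mov})=\frac{\Lambda_g(Q^{\mov})\Lambda_g(\fg^{\mov})}{\Lambda_g(\fk^{\mov})}.
\]
Multiplying these expressions and the sign $(-1)^{d/2+f}$ gives the result.
\end{proof}

\section{Averaging over the shift}\label{averaging}

Fix $c\in\cC$ and put $B=Y^c$. In this section all forms are $T'$-equivariant, and $d_{T'}$ is the equivariant differential. Let
\[
B_{\mathrm{sing}}=\bigcup_{0\ne X\in\ft'}B^X .
\]
This is a finite union of closed submanifolds, and it is contained in the singular set of $K(c)$. For a form $\omega$ that vanishes near $B_{\mathrm{sing}}$, the integral $\int_{B/T'}\omega$ is defined by means of a fixed principal connection on the complement. We first extend this integral to the differential ideal $\cJ$ of forms whose pullback to $B^X$ vanishes for every $0\ne X\in\ft'$.

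\begin{lemma}\label{collapse}
There is a smooth equivariant map $f:B\to B$, equivariantly homotopic to the identity, such that $f^*\omega$ vanishes on a fixed neighborhood of $B_{\mathrm{sing}}$ for all $\omega\in\cJ$. The functional
\[
\langle\omega\rangle=\int_{B/T'}f^*\omega
\]
vanishes on $d_{T'}\cJ$. It equals $\int_{B/T'}\omega$ if $\omega$ is closed and vanishes near $B_{\mathrm{sing}}$.
\end{lemma}

\begin{proof}
Order the orbit type strata of $T'$ in $B_{\mathrm{sing}}$ as in the proof of Proposition \ref{admissible}. Suppose that $f$ maps an invariant neighborhood $\cU$ of $B_1\cup\dots\cup B_{k-1}$ into $B_{\mathrm{sing}}$. Take a tube and a cutoff function $\chi$ for $C=B_k\setminus\cU$ as in that proof, and let $\rho$ multiply the normal coordinate by $1-\chi$. The map $\rho$ is the identity on $B_k$ and near the earlier strata, and it sends a neighborhood of $C$ into $B_k$. Equivariant maps preserve $B_{\mathrm{sing}}$, so $f\circ\rho$ maps a neighborhood of $B_1\cup\dots\cup B_k$ into $B_{\mathrm{sing}}$.

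Starting from the identity, we obtain a map $f$ that sends a neighborhood $\cU$ of $B_{\mathrm{sing}}$ into $B_{\mathrm{sing}}$. On a dense open subset of $\cU$, it takes values locally in a single $B^X$. Hence $f^*\omega=0$ on $\cU$ for $\omega\in\cJ$, and Stokes' theorem gives $\langle d_{T'}\omega\rangle=0$. If $\omega$ vanishes near $B_{\mathrm{sing}}$, then its pullback under the homotopy vanishes near $B_{\mathrm{sing}}\times[0,1]$. The last assertion follows from the homotopy formula.
\end{proof}

\begin{proposition}\label{gauss}
Let $\Omega$ be a closed form on $B$ with coefficients in $\ori Q'^c$, and let $\nabla$ be an admissible connection on $\cR$. Then
\[
\int_{\ft'}\left(\int_{\mathcal M_c(\eps')}j^*\Theta\wedge\Omega\right)d\gamma_{\ft'}(\eps')
=\int_{B/T'}e(\cR,\nabla)\wedge\Omega .
\]
In particular, the components of $B$ with $r$ odd contribute zero.
\end{proposition}

\begin{proof}
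Denote the inner integral by $F(\eps')$. It is defined off the \emph{walls}, which are the finitely many proper subspaces of $\ft'$ orthogonal to a nonzero isotropy algebra. By Stokes' theorem $F$ is locally constant there, so it takes finitely many values.

Orient $\ft'$. For a rapidly decreasing form $\phi$ of top degree on $\ft'$, put
\[
\omega_\phi=\pi_!(j^*\Theta\wedge\mu^*\phi),
\]
where $\pi_!$ now denotes integration over the fibers of $TB$. This form is closed. Over $B^X$ the map $\mu$ takes values in the hyperplane $X^\perp$, so $\mu^*\phi$ pulls back to zero. Hence $\omega_\phi\in\cJ$.

If $\phi$ has compact support off the walls, then $\omega_\phi$ vanishes near $B_{\mathrm{sing}}$. Fubini's theorem and Lemma \ref{collapse} then give
\begin{equation}\label{fubini}
\langle\omega_\phi\wedge\Omega\rangle=\int_{\ft'}F\phi .
\end{equation}
We claim that \eqref{fubini} also holds for the Gaussian form $\phi$ that represents $\gamma_{\ft'}$. Choose functions $0\le\chi_k\le1$, compactly supported off the walls and tending to $1$ there, and apply \eqref{fubini} to $\chi_k\phi$. The right side converges to $\int F\phi$. The left side is an integral over the total space of $f^*TB$, above a fixed compact set on which the action is locally free. Let $\widetilde\mu$ be the map to $\ft'$ induced by $\mu$ on this total space. The integrand is $\chi_k\circ\widetilde\mu$ times a fixed integrable form that contains the factor $\widetilde\mu^*\phi$. This factor vanishes wherever $\widetilde\mu$ is not a submersion. Where $\widetilde\mu$ is a submersion, the preimage of the walls has measure zero. Dominated convergence proves the claim.

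It remains to show that, for the Gaussian $\phi$,
\begin{equation}\label{rel}
\omega_\phi-e(\cR,\nabla)\in d_{T'}\cJ .
\end{equation}
Two Thom forms of $Q'^c$ differ by the differential of a form $\Psi$ that decreases rapidly along the fibers, and $\pi_!(j^*\Psi\wedge\mu^*\phi)\in\cJ$ as before. So we may replace $\Theta$ by the Gaussian Thom form of Mathai and Quillen \cite{MQ}, \cite[Section 7.7]{BGV}, for an invariant metric connection $\nabla^{Q'^c}$. Then $\Theta\wedge\phi$ is the Mathai-Quillen form of
\[
V=Q'^c\oplus\ft'=TB\oplus\cR
\]
for the connection $\nabla^0=\nabla^{Q'^c}\oplus d$. The form $\omega_\phi$ is obtained by restricting it to the subbundle $TB$ and integrating over the fibers. If we use instead a connection $\nabla^1=\nabla^{TB}\oplus\nabla$, the same procedure gives $e(\cR,\nabla)$.

Join $\nabla^0$ to $\nabla^1$ linearly, and let $\widetilde\Theta$ be the Mathai-Quillen form of the resulting connection over $B\times[0,1]$. Let $X\in\ft'$ be a unit vector. Over $B^X\times[0,1]$ it is an invariant section of $\cR\subset V$. It is parallel for $\nabla^0$, and it is parallel for $\nabla^1$ by tameness, so it is parallel for the whole path. There $\widetilde\Theta$ therefore contains the factor $e^{-s^2}ds$, where $s=\langle X,\cdot\,\rangle$. Since $s=0$ on $TB$, the restriction of $\widetilde\Theta$ to $TB$ vanishes over $B^X\times[0,1]$. Integrating this restriction over the fibers of $TB$ and over $[0,1]$ gives a transgression form in $\cJ$. This proves \eqref{rel}.

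The proposition now follows from \eqref{fubini}, \eqref{rel} and Lemma \ref{collapse}. For even $r$, the orientation bundles have been identified through $V=TB\oplus\cR$. Dividing by $\ft'$ shows that this agrees with the identification given by $T(B/T')\cong Q'^c/\cR$.
\end{proof}

\section{The basic index theorem}\label{mainsec}

\begin{theorem}[Basic Index Theorem]\label{main}
Let $(M,\cF)$ be a Riemannian foliation of a closed connected manifold. Let $P$ be a basic transversally elliptic differential operator between foliated Hermitian bundles with basic metric connections, and let $\sigma$ be its symbol. Then
\[
\ind_b(P)=\sum_\alpha(-1)^{d_\alpha/2}\int_{I_\alpha}e_{\cpt}(\cR)\,\Td(TI)\,
\Av_c\!\left(\pi_!\ch_g(\sigma)\,\frac{\Lambda_g(\fk^{\mov})}{\Lambda_g(Q^{\mov})}\right),
\]
where the sum is over the components $I_\alpha$ of the inertia orbifold for which the dimension $d_\alpha$ and the rank $r_\alpha$ of $\cR$ are both even.
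\end{theorem}

\begin{proof}
The identity of Corollary \ref{shifted} holds for almost every $\eps\in\ft$, and its left side does not depend on $\eps$. Integrate it against $\gamma_\ft$. In the term belonging to $c$ we have $\gamma_\ft=\gamma_\fs\times\gamma_{\ft'}$, and $\gamma_\fs$ is invariant under $\beta\mapsto\kappa\beta$. Proposition \ref{gauss} evaluates the integral over $\eps'$. By that proposition and Lemma \ref{Omega}, only the components with $d$ and $r$ even contribute, and we restrict to these. The integral over $\eps_\fs$ then produces $\Av_c$. Thus
\begin{equation}\label{flag}
|\sW|\ind_b(P)=\sum_{c\in\cC}\int_{Y^c/T'}e(\fg^c\ominus\ft)\wedge\Xi_c,
\qquad\Xi_c=(-1)^{d/2}e(\cR,\nabla)\wedge\Av_c(\Phi_c).
\end{equation}

The form $\Xi_c$ is $K(c)$-equivariant, and it has compact support in $Y^c_{\reg}$ because $\nabla$ is admissible. The map
\[
Y^c_{\reg}/T'\longrightarrow Y^c_{\reg}/(Z(c)/S)
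\]
is an orbifold fiber bundle with fiber $Z(c)/T$. Its vertical tangent bundle is associated to $\fg^c\ominus\ft$, and the Euler characteristic of the fiber is $|\sW_{Z(c)}|$. The base covers $I_c$ with degree $[N(c):Z(c)]$. By \eqref{weyl}, the term of $c$ in \eqref{flag} is therefore $|\sW_c|\int_{I_c}\Xi_c$. The $\sW$-orbit of $c$ has $|\sW|/|\sW_c|$ members, which contribute equally. Dividing by $|\sW|$ gives the theorem.
\end{proof}

Let $D_b^E$ be the basic Dirac operator of a graded basic Clifford bundle $E$. Where $Q^c$ has even rank, let $\ch_g(E/\mathbb S)$ be the relative Chern character of $E$ as a Clifford module for $Q^c$. Locally this is $\ch_g(E')$, where $E=\mathbb S(Q^c)\,\widehat\otimes\,E'$ and the spinors are graded so that the Atiyah-Singer integrand is $\widehat A\ch(E')$.

\begin{corollary}\label{dirac}
With the sum over the same components,
\[
\ind_b(D_b^E)=\sum_\alpha(-1)^{r_\alpha/2}\int_{I_\alpha}e_{\cpt}(\cR)\,\frac{\widehat A(TI)}{\widehat A(\cR)}\,
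\Av_c\!\left(\ch_g(E/\mathbb S)\,\frac{\Lambda_g(\fk^{\mov})}{\Lambda_g(Q^{\mov})}\right).
\]
\end{corollary}

\begin{proof}
For a Clifford symbol,
\[
\pi_!\ch_g(\sigma)=(-1)^{(d+r)/2}\widehat A(Q^c)^{-1}\ch_g(E/\mathbb S).
\]
Now use $\Td=\widehat A^{\,2}$ and $\widehat A(Q^c)=\widehat A(TI)\widehat A(\cR)$.
\end{proof}

\begin{remark}
The representation-valued index of \cite[Section 7]{BKR1}, for a representation $\rho$ of $O(q)$, is the basic index of $D_b^E$ twisted by the bundle associated to $\rho^*$. Corollary \ref{dirac} therefore computes it as well, without the product assumption.
\end{remark}

\section{The basic index theorem for Killing foliations}\label{killingsec}

Suppose that the sheaf $\fk$ is constant on $M$. For bundles associated to $Q$, this says that $\cF$ is a Killing foliation. The stalk, also denoted $\fk$, is then abelian \cite{Mo}, and its elements are $G$-invariant sections of the bundle $\fk\to Y$. In particular $\fk^{\mov}=0$. Let $I_{\max}$ be the union of the components of $I$ on which $\fs=\fk$. It is compact, since $\cR=0$ there and a singular point would have $0\ne\fa_y\subset\cR_y$.

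In this case the shift can be made along $\fk$, and all other components drop out.

\begin{theorem}\label{killing}
If $\fk$ is constant, then for $\beta\in\fk$ outside a finite union of hyperplanes,
\[
\ind_b(P)=\sum_{\substack{I_\alpha\subset I_{\max}\\ d_\alpha\ \mathrm{even}}}(-1)^{d_\alpha/2}\int_{I_\alpha}\Td(TI)\int_c\frac{\pi_!\ch_{g\exp i\beta}(\sigma)}{\Lambda_{g\exp i\beta}(Q^{\mov})}\,dg .
\]
\end{theorem}

\begin{proof}
Killing fields are linear in normal coordinates at their zeros. By compactness, only finitely many subspaces of $\fk$ occur as isotropy algebras $\ft_y$, and they have finitely many weights on $Q\oplus\fg$. Choose $\beta$ outside the proper ones, and outside the kernels of the nonzero weights of $\fk$ at the points where $\ft_y=\fk_y$.

Write $\beta=(v,\beta')$ as a section of $Q'\oplus\ft$. For $\zeta\in T_TY$ we have $\langle j\zeta,v\rangle=-\langle\mu\zeta,\beta'\rangle=0$. So the symbols $\sigma'(j\zeta-tv)$, $t\ge0$, form a homotopy. For $t>0$ their support lies over $\{v=0\}$, which is the union of the closed strata $\Sigma$ with $\ft_y=\fk_y$.

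Along such a stratum, $j$ and $j^*$ are inverse isometries between $\cN$ and the part of $Q'$ on which $S$ has no fixed vector. Differentiate the identity $j^*v+\beta'_Y=0$ in a normal direction $w$. By $S$-invariance, $d\beta'(w)=0$ and $\nabla_wv$ lies in that part of $Q'$. Hence $\nabla_wv=-j(\beta w)$. Take $t=1/\delta$ and rescale as in the proof of Proposition \ref{localization}. The limit is $u^\beta$, where $u(x;\zeta,\nu)=\sigma'(j(\zeta+\nu))$.

Lemma \ref{push} and \eqref{kawasaki} now give the formula of Corollary \ref{shifted}, restricted to these strata, with $\eps'=0$ and with $\beta$ in place of $\eps_\fs$. Here $j:T_T\Sigma^c\to Q'^c$ is an isomorphism, so each term equals $\int_{\Sigma^c/T'}\Omega_c(\kappa\beta)$. Apply Lemma \ref{Omega} and the second paragraph of the proof of Theorem \ref{main}, and then replace $\beta$ by $\kappa\beta$.
\end{proof}

If the isotropy groups are connected, then $I_{\max}$ is the deepest stratum $W_{\max}$ of \cite{GL}, and Theorem \ref{killing} has the form of \cite[Theorem 1]{GL}. In general the other components of the isotropy groups add twisted sectors, as in Kawasaki's theorem.

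\section{An example of transverse signature}\label{signature}

Under the assumptions of \cite{GL}, the index vanishes when $W_{\max}$ is empty. The following foliation has an abelian Molino sheaf $\fk\neq0$ and trivial isotropy groups, so that $W_{\max}=\varnothing$. Its index is nonzero and comes entirely from $e_{\cpt}(\cR)$.

Let $\mathfrak o$ be an order in a quaternion division algebra over $\mathbb Q$ that splits over $\R$, so that $\mathfrak o$ is a lattice in $M_2(\R)$. Let $\Gamma$ be a torsion-free subgroup of finite index in the group of units of norm one. Then $X=\Gamma\backslash\mathbb H^2$ is a closed surface, of genus $\mathsf g\ge2$. Put
\[
M=(\Gamma\ltimes\mathfrak o)\backslash(\mathbb H^2\times M_2(\R)),
\]
where $\Gamma$ acts on matrices by left multiplication and $\mathfrak o$ acts by translation. Taking the first column of a matrix defines a submersion onto $\mathbb H^2\times\R^2$. Its fibers descend to a foliation $\cF$ of codimension four on the closed manifold $M$. The group $SL_2(\R)\ltimes\R^2$ acts transitively on $\mathbb H^2\times\R^2$ with compact stabilizers, so $\cF$ is Riemannian.

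The first column map is injective on $\mathfrak o\cong\mathbb Z^4$, because nonzero elements of $\mathfrak o$ are invertible matrices. So its image is not discrete. The identity component of the closure of the image is a $\Gamma$-invariant subspace, and hence is all of $\R^2$. The closure of the holonomy pseudogroup is therefore generated by $\Gamma\ltimes\R^2$, which acts freely. We conclude that
\[
I=X,\qquad\cR=\fk=V:=\Gamma\backslash(\mathbb H^2\times\R^2),\qquad Q=TX\oplus V .
\]
As complex line bundles, $V^{\otimes2}\cong TX^{\pm1}$. So the flat bundle $V$ has Euler number $\pm(\mathsf g-1)$.

For the signature operator, $\ch(E/\mathbb S)$ has constant term $4$. Corollary \ref{dirac} gives
\[
\operatorname{Sign}(M,\cF)=\pm4\int_Xe(V)=\pm4(\mathsf g-1).
\]
This can be checked directly. The basic forms are the forms on $X$ with values in the flat bundle $\Lambda V^*$. The basic signature is thus the signature of $H^1(X;V^*)$, which is $\pm4(\mathsf g-1)$ by Meyer's formula \cite{Mey}.

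After passing to a subgroup of index two in $\Gamma$, we may assume that $\mathsf g-1$ is even. Then $Q$ is spin, and the basic spin Dirac operator has index $\pm(\mathsf g-1)\ne0$. Hence the assumption of trivial holonomy cannot be dropped from \cite[Theorem 1]{GL}, nor from the vanishing theorem in \cite[Corollary 1]{GL}.

\section{The basic Euler characteristic}\label{euler}

The basic Euler characteristic $\chi(M,\cF)$ is the index of the basic de Rham operator \cite[Section 2.5]{BKR1}. It was expressed in \cite[Theorem 10.1]{BKR1} through twisted basic Euler characteristics of leaf closures. The next formula involves only closed orbifolds and positive weights. We write $\chi^{\mathrm{orb}}(I_\alpha)=\int_{I_\alpha}e(TI)$.

\begin{theorem}[Basic Gauss-Bonnet formula]
For every Riemannian foliation of a closed connected manifold,
\[
\chi(M,\cF)=\sum_{r_\alpha=0}\chi^{\mathrm{orb}}(I_\alpha)\int_c\det\left(1-g\mid\fk/\fs\right)dg .
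\]
The components $I_\alpha$ in this sum are compact.
\end{theorem}

\begin{proof}
For the de Rham symbol,
\[
\pi_!\ch_g(\sigma)=(-1)^{(d+r)/2}e(Q^c)\Td(Q^c)^{-1}\Lambda_g(Q^{\mov}).
\]
The poles in \eqref{Phi} therefore cancel. The integrand of Theorem \ref{main} contains the factor $e_{\cpt}(\cR)\,e(Q^c)$, of degree $d+2r$, and so it vanishes unless $r=0$. If $r=0$, there are no singular points, and $Q^c=TI$ and $\fk^{\mov}\cong\fk/\fs$. Only the degree zero part $\det(1-g\mid\fk/\fs)$ of $\Lambda_g(\fk^{\mov})$ then contributes. Components of odd dimension have $\chi^{\mathrm{orb}}=0$.
\end{proof}

\begin{example}
We compare with three suspensions whose basic cohomology is computed directly in \cite[Section 10.2]{BKR1}. In each case the value found there is $2$.
\begin{enumerate}
\item For an irrational rotation of $S^2$, the components with $r=0$ are the two poles. Each has $c=SO(2)$ and weight $1$, so the sum is $2$.
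\item For a dense subgroup of $SO(3)$ acting on $S^2$, the orbifold $I$ is one point, with $c=SO(2)$. Its weight is $\frac1{2\pi}\int_0^{2\pi}(2-2\cos\vartheta)\,d\vartheta=2$.
\item Consider the action on the $2$-torus generated by $-1$ and an irrational translation along one factor. The components with $r=0$ are two points with local group $\mathbb Z_2$, which acts on $\fk=\R$ by the sign. Each contributes $\frac12\cdot2$, so the sum is again $2$.
\end{enumerate}
\end{example}

\end{document}
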